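# Fast diffusion near extinction on arbitrary domains and on hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global Harnack principle for Sobolev-subcritical fast diffusion in every bounded domain, with no assumption on the boundary. We also prove that nonnegative solutions converge to a single profile, uniformly in relative error, with the rates known for smooth domains. On hyperbolic space we prove convergence in relative error for all nonnegative finite-energy solutions; this was known only for radial data. The proofs also cover measurable coefficients and nonlocal operators. The main tool is a De Giorgi iteration for the quotient of a solution by a steady state, with constants that depend only on the exponent and the Sobolev constant.

## 1. Introduction

Let $0<m<1$, $p=1/m$, $\theta=\frac{p-1}{p+1}$ and $\beta(s)=|s|^{p-1}s$. We study
$$\partial_tu+Lv=0,\qquad u=\beta(v),\qquad u(0)=u_0 .\tag{1.1}$$
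The model case is $L=-\Delta$ with zero Dirichlet data, that is, $u_t=\Delta u^m$. Solutions vanish at a finite time $T$. Put
$$v(t)=\big((1-m)(T-t)\big)^{\frac1{p-1}}z(\tau),\qquad \tau=\frac1{1-m}\log\frac T{T-t}.$$
Then
$$\partial_\tau\beta(z)+Lz=\beta(z).\tag{1.2}$$
A *steady state* is a nonzero finite-energy solution of $LV=\beta(V)$. For a positive steady state $V$, let $\mu_+$ be the least eigenvalue larger than $p$ of
$$L\varphi=\mu V^{p-1}\varphi,\tag{1.3}$$
and set
$$\lambda=\mu_+/p-1,\qquad \eta(\tau)=\|z(\tau)/V-1\|_\infty .$$
Thus $\eta$ is the relative error, and $\lambda$ is the decay rate predicted by linearization. We write $Q(t)=\langle Lv(t),v(t)\rangle/\|v(t)\|_{p+1}^2$, and $1/S$ for the infimum of this quotient over all nonzero finite-energy functions.

### Previous results

*Bounded domains.* Let $m>\frac{n-2}{n+2}$. Convergence of $z$ to steady states along subsequences goes back to Berryman and Holland [BH]; see also [SV]. For nonnegative solutions in smooth domains, much more is known.

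- DiBenedetto, Kwong and Vespri [DKV] proved the global Harnack principle $z\asymp\operatorname{dist}(\cdot,\partial\Omega)$.
- Feireisl and Simondon [FS] proved that the limit is unique.
- Bonforte, Grillo and Vázquez [BGV] proved that $\eta\to0$.
- Bonforte and Figalli [BF] obtained the sharp rate for nondegenerate limits, and Jin and Xiong [JX2] obtained an algebraic rate in general.
- Choi, McCann and Seis [CMS] proved that either $\eta\le Ce^{-\lambda\tau}$ or $\eta\ge c/\tau$.

Energy methods [A, AM, AIM] give optimal rates in $H^1_0$, also for some sign-changing or degenerate limits. The restricted fractional Laplacian is treated in [AS, KY]. To my knowledge, all existing proofs of the global Harnack principle and of $\eta\to0$ need a boundary of class at least $C^{1,1}$, and both statements were open even for Lipschitz domains.

*Hyperbolic space.* Grillo and Muratori [GM] proved $\eta\to0$ for radial data and left the nonradial case open. They also asked whether distinct ordered data can have the same extinction time. Bhakta, Ganguly, Karmakar and Mazumdar [BGKM] obtained a rate for $\eta$ when the data are radial, $p>2$ and $3\le n\le5$.

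### New results

**Theorem 1.** Let $\Omega\subset\mathbb R^n$, $n\ge2$, be any bounded connected open set. Let $L=-\operatorname{div}(\mathbf A\nabla)$ on $H^1_0(\Omega)$, with $\mathbf A$ symmetric, bounded, measurable and uniformly elliptic. Let $G$ be its Green function, fix $x_0\in\Omega$, and put $g=\min\{G(\cdot,x_0),1\}$. Let $\frac{n-2}{n+2}<m<1$ and $0\le u_0\in H^{-1}(\Omega)$, $u_0\neq0$.

**(a)** For $0<t_0\le t<T$,
$$C^{-1}(T-t)^{\frac m{1-m}}g\le u^m(t)\le C(T-t)^{\frac m{1-m}}g\quad\text{in }\Omega .$$
The constant depends on the solution only through $t_0/T$ and an upper bound for $Q(t_0/2)$.

**(b)** There is a positive steady state $V$ for which $\eta(\tau)\to0$.

**(c)** Either $\eta\le Ce^{-\lambda\tau}$ for large $\tau$, or $p$ is an eigenvalue of (1.3) and $c\tau^{-1}\le\eta\le C\tau^{-\omega}$ for large $\tau$ and some $\omega>0$.

**(d)** Parts (b) and (c) also hold for sign-changing $u_0$ if $z(\tau_k)$ tends in $L^{p+1}$ to a positive steady state along some sequence $\tau_k\to\infty$. This happens for $u$ or for $-u$ whenever $Q(t)<2^\theta/S$ at some time. Such solutions therefore have one sign before they vanish.

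The assumption $m<1$ matters here. For the heat equation in a general bounded domain, a solution at a positive time need not be bounded by a multiple of the first eigenfunction [DS].

**Theorem 2.** Let $L=-\Delta$ on $\mathbb H^n$, with $n\ge3$ and $\frac{n-2}{n+2}<m<1$. Let $0\le u_0\in H^{-1}(\mathbb H^n)$, $u_0\ne0$. Then there is a point $x_*$ such that, for the positive steady state $V$ centred at $x_*$,
$$\eta(\tau)\le Ce^{-\lambda\tau}\quad\text{for large }\tau .$$
Moreover, for each $\tau_0>0$, $z(\tau)\asymp e^{-(n-1)d(\cdot,x_*)}$ uniformly for $\tau\ge\tau_0$.

This covers all nonnegative data in $L^q$ with $\frac{2n}{n+2}\le q\le2$. No symmetry, pointwise decay or energy threshold is assumed.

**Theorem 3.** Let $\Omega\subset\mathbb R^n$ be bounded and open, $0<s\le1$ and $n>2s$. Let $L$ be self-adjoint on $L^2(\Omega)$, with $e^{-tL}$ sub-Markovian. Suppose $L^{-1}$ has a kernel with $0<G(x,y)\le C|x-y|^{2s-n}$.

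**(a)** If $\frac{n-2s}{n+2s}<m<1$, then Theorem 1 holds with $H^1_0$ replaced by the form domain of $L$ and $g$ replaced by any positive steady state.

**(b)** Write $d=\operatorname{dist}(\cdot,\partial\Omega)$. One may take $g=d^\gamma$ in (a) if
$$c\,d(x)^\gamma d(y)^\gamma\le G(x,y)\le C\,d(x)^\gamma|x-y|^{2s-n-\gamma}.$$

**(c)** In the setting of (b), or for the operators of Theorem 1, let $m\in(0,1)$ be arbitrary and $0\le u_0\in L^\infty$, $u_0\ne0$. Then $u^m(t)\asymp g$, locally uniformly in $t\in(0,T)$.

Part (a) includes the restricted and spectral fractional Laplacians on every bounded domain. For kernels as in (b), Bonforte, Ibarrondo and Ispizua [BII] proved upper boundary estimates and anticipated anomalous boundary behaviour. By (c), none occurs at positive times for self-adjoint $L$ and bounded solutions.

**Corollary 4.** In the setting of Theorem 1, 2 or 3(a), if $0\le u_0\le\tilde u_0$ and $u_0\neq\tilde u_0$, then $T(u_0)<T(\tilde u_0)$.

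This answers the question of [GM] on ordered data negatively for finite-energy solutions.

### Method

Jin, Ros-Oton and Xiong [JRX], following [JX1], divide a solution by a Green function and apply De Giorgi's method to the weighted equation for the quotient. Their weighted inequalities come from flattening the boundary.

We divide by a steady state instead. For $L=-\Delta$, the quotient $w=z/V$ solves
$$V^{p+1}\partial_\tau w^p=\operatorname{div}(V^2\nabla w)+V^{p+1}(w^p-w).$$
The ordinary Sobolev inequality for $wV$ reads
$$\Big(\int|w|^{p+1}V^{p+1}\Big)^{\frac2{p+1}}\le S\int\big(V^2|\nabla w|^2+V^{p+1}w^2\big).$$
It has exactly the weights of the equation, and it gains integrability because $p+1>2$. So the iteration needs no information about the boundary. Linear estimates in a similar spirit, for conditioned Brownian motion in arbitrary planar domains, go back to [CM].

## 2. The general setting

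Let $H$ be an infinite-dimensional real Hilbert space of functions on a $\sigma$-finite measure space. Denote its inner product by $E$, and write $E(f)=\|f\|_H^2$. Let $L:H\to H^*$ be the Riesz map and $G=L^{-1}$. We assume:

- **(H1)** $H$ is dense in $L^{p+1}$, and $\|f\|_{p+1}^2\le SE(f)$. Hence $L^{1+m}$ is densely embedded in $H^*$.
- **(H2)** If $f\in H$, then $f_\pm\in H$ and $E(f_+,f_-)\le0$. Hence $E(f_+)\le E(f,f_+)$.
- **(H3)** Bounded sequences in $H$ have a.e. convergent subsequences.
- **(H4)** $Gf>0$ a.e. whenever $0\le f\in L^{1+m}$ and $f\ne0$.

These properties are standard for the energy spaces in Theorems 1, 2 and 3(a). In Theorems 1 and 3(a) the embedding $H\subset L^{p+1}$ is also compact. For 3(a), the Hardy–Littlewood–Sobolev inequality gives $H\subset L^{2n/(n-2s)}$, the operator $G$ is compact on $L^2$, and one interpolates.

Inequalities between functions are understood almost everywhere. The facts in this section are classical for the Laplacian [BH, BC]. We check that they hold in this setting.

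**Solutions.** The functional $\frac1{1+m}\int|u|^{1+m}$ is convex and lower semicontinuous on $H^*$. Its subdifferential is $\beta(v)\mapsto Lv$, for $v\in H$. By the solution of (1.1) we mean its gradient flow. By [Bz, Theorems 3.1, 3.2 and Corollary 4.4], for $u_0\in H^*$:

- $u$ is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$, with values in $H^*$;
- for every $t>0$, $v(t)\in H$ and the right derivative of $u$ is $-Lv(t)$;
- $E(v(t))$ is nonincreasing and right-continuous;
- $u$ is the limit of the implicit Euler scheme.

The Euler step $\beta(v)+hLv=f$ preserves order, as one sees by testing the difference of two such equations with $(v_1-v_2)_+$. Hence the flow preserves order. If $u_0\ge0$, comparison of $u$ with $k^{-p/(p-1)}u(kt)$, $k\ge1$, gives the Bénilan–Crandall inequality
$$v(s)\le(s/t)^{\frac1{p-1}}v(t),\qquad s\ge t>0.\tag{2.1}$$

**Dissipation.** Let $\chi(s)=|s|^{\frac{p-1}2}s$, $y=\chi(v)$ and $c_p=4p/(p+1)^2$. By Cauchy–Schwarz,
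$$c_p(\chi(a)-\chi(b))^2\le(\beta(a)-\beta(b))(a-b).$$
So, for $t>0$, $y$ is continuous in $L^2$ and $v$ is continuous in $L^{p+1}$.

With $\delta_hu=u(\cdot+h)-u$ we have $\frac12\frac d{dt}\|\delta_hu\|_{H^*}^2=-\int\delta_hu\,\delta_hv$. Integrate, divide by $h^2$ and let $h\downarrow0$. This gives $y\in H^1_{\rm loc}((0,\infty);L^2)$ and
$$c_p\int_s^t\|y'\|_2^2\le\tfrac12E(v(s))-\tfrac12E(v(t)).\tag{2.2}$$

**Chain rule.** Fix $b\in H$ and $\sigma\in\{\pm1\}$. Set
$$\phi=(\sigma(v-b))_+,\qquad F=\int_{\{\phi>0\}}\int_b^v(s-b)\beta'(s)\,ds .$$
Then $F$ is locally Lipschitz, and
$$F\asymp\int\phi^2(|v|+|b|)^{p-1},\qquad F'=\sigma\langle\beta(v)',\phi\rangle\quad\text{a.e.}\tag{2.3}$$
The first relation follows from homogeneity, with constants depending only on $p$. For the second, the integrand is convex in $u=\beta(v)$, with derivative $\sigma\phi$. Hence $\delta_hF$ lies between $\sigma\langle\delta_hu,\phi(t)\rangle$ and $\sigma\langle\delta_hu,\phi(t+h)\rangle$. Since $\phi$ is locally bounded and weakly continuous in $H$, the claim follows. The same statement holds for $z$ in place of $v$.

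**Extinction.** Let $M=\|y\|_2^2=\|v\|_{p+1}^{p+1}$. By (2.3) with $b=0$, we have $M'=-\frac{p+1}pE(v)$. Thus, while $v\ne0$,
$$(\|v\|_{p+1}^{p-1})'=-(1-m)Q\le-(1-m)/S,$$
and so $0<T<\infty$ when $u_0\neq0$. By (2.2),
$$-\tfrac12E(v)'\ge c_p\frac{(M')^2}{4M}=-\frac{E(v)M'}{(p+1)M}.$$
Hence $Q$ is nonincreasing. Call its limit $Q_\infty$. Since $\|z\|_{p+1}^{p-1}$ is the mean of $Q$ over $(t,T)$,
$$1/S\le\|z\|_{p+1}^{p-1}\le Q(t),\qquad E(z)\le Q(t)^{1/\theta},\qquad\|z\|_{p+1}^{p-1}\to Q_\infty.\tag{2.4}$$

**Rescaled energy.** Put
$$J(f)=\tfrac12E(f)-\tfrac1{p+1}\|f\|_{p+1}^{p+1},\qquad\nabla J(f)=f-G\beta(f)\in H,\qquad Y=\chi(z).$$
Since $E(z)=Q\|z\|_{p+1}^2$, we have $J(z(\tau))\to J_\infty:=\frac\theta2Q_\infty^{1/\theta}$. Let $\mathcal J(\tau)=J(z(\tau))-J_\infty$.

In the new variables, (2.2) becomes the distributional inequality
$$\tfrac12E(z)'-\tfrac1pE(z)\le-c_p\big\|Y'-\tfrac{p+1}{2p}Y\big\|_2^2 .$$
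Expand the square and use $\frac p{p+1}(\|Y\|_2^2)'=\|Y\|_2^2-E(z)$. This gives the first inequality in
$$\mathcal J'\le-c_p\|Y'\|_2^2,\qquad\|\nabla J(z)\|_H=\|\beta(z)'\|_{H^*}\le C\|Y'\|_2\quad(\text{a.e. }\tau\ge1).\tag{2.5}$$
The second follows from $\beta(z)=|Y|^\theta Y$, Hölder's inequality, (H1) and (2.4). In particular $\mathcal J$ decreases to $0$, and $\nabla J(z(\tau_k))\to0$ along some sequence $\tau_k\to\infty$.

Suppose that $\mathcal J^{1-\vartheta}\le C\|\nabla J(z)\|_H$ on an interval $(\tau_1,\tau_2)$, with $\tau_1\ge1$ and $0<\vartheta\le\frac12$. By (2.5), $-(\mathcal J^\vartheta)'\ge c\|Y'\|_2$ where $\mathcal J>0$, and $Y$ is constant once $\mathcal J=0$. Hence, on that interval,
$$\int_{\tau}^{\tau_2}\|Y'\|_2\le C\mathcal J(\tau)^\vartheta,\qquad\mathcal J'\le-c\mathcal J^{2-2\vartheta}.\tag{2.6}$$

A steady state $V$ is called a *profile* of $z$ if $z(\tau_k)\to V$ in $L^{p+1}$ for some $\tau_k\to\infty$. In that case $\|V\|_{p+1}^{p-1}=Q_\infty$ and $J(V)=J_\infty$.

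## 3. De Giorgi estimates for the quotient

In Sections 3–6, $V$ is a positive steady state.

**Lemma 5.** Given $A\ge1$ and $\ell>0$, there is $\varepsilon=\varepsilon(A,\ell,\theta)>0$ with the following property. Let $F_0\ge F_1\ge\dots\ge0$ be Lipschitz on $[0,\ell]$, and let $e_j\ge0$ be functions such that, a.e.,
$$F_{j+1}'+e_{j+1}\le A2^jF_j,\qquad F_{j+1}\le A4^jF_j^\theta e_{j+1}.$$
If $\sup F_0\le\varepsilon$, then $F_j(\ell)\to0$.

*Proof.* Let $t_j=\ell(1-2^{-j})$ and $s_j=\sup_{[t_j,\ell]}F_j$. We may assume $s_j>0$. With $\Lambda=(A4^js_j^\theta)^{-1}$, we have $F_{j+1}'+\Lambda F_{j+1}\le A2^js_j$ on $[t_j,\ell]$. Using $e^{-x}\le1/x$,
$$s_{j+1}\le s_je^{-\Lambda\ell2^{-j-1}}+A2^js_j/\Lambda\le C8^js_j^{1+\theta}.$$
If $s_0\le C^{-1/\theta}8^{-1/\theta^2}$, induction gives $s_j\le8^{-j/\theta}s_0$. ∎

**Proposition 6.** Let $z$ be a rescaled solution of any sign, and put $W=|z|+V$. Let either $\sigma=1$ and $\delta>0$, or $\sigma=-1$ and $0<\delta\le\frac14$. For each $\ell>0$ there is $\varepsilon=\varepsilon(p,S,\ell)>0$ such that, for $\tau_0>0$, the bound
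$$\sup_{[\tau_0,\tau_0+\ell]}\int\big(\sigma(z-V)-\delta V\big)_+^2W^{p-1}\le\varepsilon\min\{\delta,1\}^2$$
implies $\sigma(z-V)\le2\delta V$ at time $\tau_0+\ell$.

*Proof.* Put $\bar\delta=\min\{\delta,1\}$ and $\delta_j=\delta(2-2^{-j})$. Define
$$b_j=(1+\sigma\delta_j)V,\qquad\phi_j=(\sigma(z-b_j))_+=(\sigma(z-V)-\delta_jV)_+ .$$
Let $F_j$ be the corresponding quantity in (2.3). It is nonincreasing in $j$. On $\{\phi_j>0\}$ we have $V\le b_j\le z$ if $\sigma=1$, and $V/2\le b_j\le V$ if $\sigma=-1$. Thus $F_j\asymp\int\phi_j^2W^{p-1}$.

On $A_j=\{\phi_{j+1}>0\}$ we have $\delta V\le2^{j+1}\phi_j$. Consequently, on $A_j$,
$$|z-V|\le\phi_j+2\delta V\le C2^j\phi_j,\qquad W\le|z-V|+2V\le C2^j\phi_j/\bar\delta .$$
By (2.3), (1.2) and (H2),
$$\begin{aligned}F_{j+1}'&=-E\big(\sigma(z-b_{j+1}),\phi_{j+1}\big)+\sigma\int\big(\beta(z)-(1+\sigma\delta_{j+1})V^p\big)\phi_{j+1}\\&\le-E(\phi_{j+1})+\int\big(pW^{p-1}|z-V|+2\delta V^p\big)\phi_{j+1}\\&\le-E(\phi_{j+1})+C2^jF_j .\end{aligned}$$
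By Hölder's inequality and (H1),
$$F_{j+1}\le C\|\phi_{j+1}\|_{p+1}^2\Big(\int_{A_j}W^{p+1}\Big)^\theta\le CE(\phi_{j+1})\big(4^jF_j/\bar\delta^2\big)^\theta .$$
Apply Lemma 5 to $F_j/\bar\delta^2$, with $e_j=E(\phi_j)/\bar\delta^2$. ∎

Define $D(\tau)=\|Y(\tau)-\chi(V)\|_2$, so that $D^2\asymp\int(z-V)^2W^{p-1}$.

**Corollary 7.** There are $\varepsilon_0,C>0$, depending only on $p$ and $S$, such that $D(\tau+s)\le CD(\tau)$ for $0\le s\le2$, and
$$D(\tau)\le\varepsilon_0\quad\Longrightarrow\quad\eta(\tau+s)\le CD(\tau)\quad\text{for }1\le s\le2 .$$

*Proof.* Let $F$ be the sum over both signs of the quantity in (2.3), with $b=V$. Then $F\asymp D^2$ and
$$F'=-E(z-V)+\int(\beta(z)-V^p)(z-V)\le CF .$$
This proves the first claim. For the second, apply Proposition 6 with both signs, $\ell=1$, and $\delta$ a large multiple of $D(\tau)$. ∎

We also need a stationary version. Let $\mathcal H$ be the $L^2$ space with weight $V^{p-1}$, with inner product $(\cdot,\cdot)_V$ and norm $\|\cdot\|_V$. Let $\mathcal X$ be the Banach space with norm $\|f/V\|_\infty$. Both $H$ and $\mathcal X$ embed in $L^{p+1}\subset\mathcal H$.

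**Lemma 8.**

(i) Let $\mathcal K\subset L^{1+m}$ be a compact set of nonnegative nonzero functions. There is $c>0$ such that $Gh\ge cV$ for all $h\in\mathcal K$.

(ii) If $f\in H$ and $Lf$ is a function with $|Lf|\le AV^{p-1}(|f|+V)$, then $f\in\mathcal X$.

*Proof.* We claim that there is $\varepsilon=\varepsilon(A,p,S)>0$ such that, for $f\in H$,
$$Lf\le AV^{p-1}(|f|+V)\ \text{ and }\ \|f_+\|_V\le\varepsilon\quad\Longrightarrow\quad f\le V/2 .$$
Put $\phi_j=(f-\frac12(1-2^{-j})V)_+$ and $F_j=\|\phi_j\|_V^2$. On $\{\phi_{j+1}>0\}$ we have $|f|+V\le C2^j\phi_j$. Since $LV\ge0$,
$$E(\phi_{j+1})\le E(f,\phi_{j+1})\le CA2^jF_j .$$
As before, $F_{j+1}\le CE(\phi_{j+1})(4^jF_j)^\theta$. Lemma 5, applied to constant functions, proves the claim.

For (ii), apply the claim to $\pm f/k$ with $k$ large.

For (i), take $f=V-kGh$, which satisfies $Lf\le V^p$. By (H4), $\|f_+\|_V\downarrow0$ as $k\to\infty$. The convergence is uniform on $\mathcal K$ by Dini's theorem. So $kGh\ge V/2$ for some $k$ independent of $h$. ∎

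## 4. The global Harnack principle

**Proposition 9.** Let $u_0\ge0$ and $\ell>0$, and let $\mathcal K\subset L^{p+1}\setminus\{0\}$ be compact. If $\tau\ge2\ell$ and $z([\tau-\ell,\tau])\subset\mathcal K$, then
$$C^{-1}V\le z(\tau)\le CV,$$
where $C$ depends only on $H,p,V,\mathcal K$ and $\ell$. In particular, $z\asymp V$ locally uniformly in $\tau>0$.

*Proof.* The continuous functionals $f\mapsto\int(f-V-\delta V)_+^2(|f|+V)^{p-1}$ decrease to $0$ as $\delta\to\infty$. By Dini's theorem they do so uniformly on $\mathcal K$. Proposition 6 gives the upper bound.

For the lower bound we use the dual equation $\partial_tGu=-v$, as in the Green function method described in [BII]. By (2.1),
$$Gu(t)=\int_t^Tv(s)\,ds\le(T/t)^{\frac1{p-1}}(T-t)\,v(t).\tag{4.1}$$
Thus $z\ge(1-m)(t/T)^{1/(p-1)}G(z^p)$, and Lemma 8(i) applies. ∎

## 5. Convergence in relative error

**Proposition 10.** Let $z$ have any sign. If the positive steady state $V$ is a profile of $z$, then $\eta(\tau)\le C\tau^{-\omega}$ for large $\tau$ and some $\omega>0$.

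*Proof.* We use Simon's reduction [Si] in the space $\mathcal X$, where the nonlinearity is analytic near $V$.

*Step 1: the linearized operator.* The embedding $H\subset\mathcal H$ is dense, and it is compact. Indeed, if $f_k\rightharpoonup0$ in $H$, then (H3) gives $f_k^2\rightharpoonup0$ in $L^{(p+1)/2}$, and $V^{p-1}$ lies in the dual space.

So (1.3) has eigenvalues $\mu_i\to\infty$, and its eigenfunctions form an orthogonal basis of both $\mathcal H$ and $H$. They lie in $\mathcal X$ by Lemma 8(ii).

Let $Kf=G(V^{p-1}f)$, so that $E(Kf,h)=(f,h)_V$. Since $K$ preserves positivity and $KV=V$, it is bounded on $\mathcal X$. Let $P$ be the orthogonal projection onto the eigenspace $\mathcal N$ for $\mu=p$, which may be trivial.

The operator $A_0=\mathrm{Id}-pK+P$ is diagonal in this basis, and is invertible on $\mathcal H$ and on $H$. It is also invertible on $\mathcal X$. To see this, suppose $f\in\mathcal H$ and $A_0f\in\mathcal X$. Then $\tilde f=pKf\in H$ satisfies $f-\tilde f\in\mathcal X$ and $L\tilde f=pV^{p-1}f$. Lemma 8(ii) gives $\tilde f\in\mathcal X$, and so $f\in\mathcal X$.

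*Step 2: a gradient inequality.* On the ball $\mathcal B=\{\|w-V\|_{\mathcal X}<\frac12\}$ define
$$\mathcal M(w)=w-G(w^p)+P(w-V)\in\mathcal X .$$
This map is analytic, by the binomial series for $(w/V)^p$ in $L^\infty$. Also $\mathcal M(V)=0$ and $\mathcal M'(V)=A_0$.

By the analytic inverse function theorem, for small $\xi\in\mathcal N$ there is $w_\xi$, analytic in $\xi$, with $\mathcal M(w_\xi)=\xi$ and $w_0=V$. The identity
$$w_\xi=G(w_\xi^p)-P(w_\xi-V)+\xi$$
shows that $w_\xi$ is also analytic with values in $H$. So $\Gamma(\xi)=J(w_\xi)$ is analytic. Łojasiewicz's inequality in finite dimensions gives $\vartheta\in(0,\frac12)$ with $|\Gamma(\xi)-\Gamma(0)|^{1-\vartheta}\le C|\nabla\Gamma(\xi)|$ near $0$.

Suppose that $\eta(\tau)\le\delta$ at some $\tau\ge1$, with $\delta$ small. Put $\xi=P(z-V)$ and $\zeta=z-w_\xi$. Then
$$\nabla J(z)=\mathcal M(z)-\mathcal M(w_\xi)=A_0\zeta-G\big(z^p-w_\xi^p-pV^{p-1}\zeta\big).$$
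The last bracket is bounded by $C\delta V^{p-1}|\zeta|$, so its image under $G$ has $H$-norm at most $C\delta\|\zeta\|_H$. Hence $\|\zeta\|_H\le C\|\nabla J(z)\|_H$.

The map $\nabla J$ is Lipschitz on $\mathcal B\cap H$ for the norm of $H$. Therefore
$$|J(z)-\Gamma(\xi)|\le C\|\nabla J(z)\|_H^2,\qquad|\nabla\Gamma(\xi)|\le C\|\nabla J(w_\xi)\|_H\le C\|\nabla J(z)\|_H .$$
Since $\Gamma(0)=J_\infty$ and $\nabla J(z)$ is bounded, we obtain
$$\eta(\tau)\le\delta\quad\Longrightarrow\quad\mathcal J(\tau)^{1-\vartheta}\le C\|\nabla J(z(\tau))\|_H.\tag{5.1}$$

*Step 3: the solution stays near $V$.* By Corollary 7 there is $\varepsilon_1>0$ such that $D(\tau-1)\le\varepsilon_1$ implies $\eta(\tau)\le\delta$. Take $\tau_k\to\infty$ with $D(\tau_k)\to0$. For large $k$, let $[\tau_k,\tau^*)$ be the maximal interval on which $D<\varepsilon_1$. Corollary 7 gives $\tau^*>\tau_k+1$.

On $[\tau_k+1,\tau^*)$, (5.1) and (2.6) yield
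$$D(\tau)\le CD(\tau_k)+C\mathcal J(\tau_k)^\vartheta<\varepsilon_1/2$$
if $k$ is large. Since $D$ is continuous, $\tau^*=\infty$. Now (2.6) gives
$$D(\tau)\le\int_\tau^\infty\|Y'\|_2\le C\mathcal J(\tau)^\vartheta\le C\tau^{-\vartheta/(1-2\vartheta)}.$$
Corollary 7 completes the proof. ∎

## 6. The rate

**Proposition 11.** Suppose $\eta\to0$. Then either $\eta\le Ce^{-\lambda\tau}$ for large $\tau$, or $p$ is an eigenvalue of (1.3) and $\eta\ge c/\tau$ for large $\tau$.

*Proof.* We split into modes as in [MZ, CMS]. We do so in the dual norm, which avoids any pointwise estimate of $\partial_\tau z$. Throughout, $\tau$ is large. Put
$$f=\frac{z^p-V^p}{pV^{p-1}},\qquad R=z-V-f,\qquad I=\|f\|_V^2,\qquad\psi=Kf .$$
Then $|R|\le C\eta|f|$ and $I\asymp D^2\le C\eta^2$. The function $\psi$ is locally Lipschitz in $H$, and (1.2) gives $\psi'=\psi-(f+R)/p$. For any spectral projection $\Pi$ of (1.3),
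$$\tfrac12E(\Pi\psi)'=(\Pi f,\psi')_V=E(\Pi\psi)-\tfrac1p\|\Pi f\|_V^2+O(\eta I).$$

Let $\Pi_-,\Pi_0,\Pi_+$ correspond to $\mu<p$, $\mu=p$ and $\mu>p$. The first two have finite rank. Put $x_i=E(\Pi_i\psi)$, $I_+=\|\Pi_+f\|_V^2$ and $\kappa=\frac1p-\frac1{\mu_+}$. Then $I_+\ge\mu_+x_+$, $I\asymp x_-+x_0+I_+$, and
$$x_-'\ge cx_--C\eta I,\qquad|x_0'|\le C\eta I,\qquad x_+'\le-2\kappa I_++C\eta I.\tag{6.1}$$

Wherever $x_--x_0-x_+>0$, we have $I\le C(x_-+I_+)$, so this difference has nonnegative derivative. Since it tends to $0$, it is never positive. Hence $I\le C(x_0+I_+)$.

It follows that $x_+'\le-\kappa I_++Cx_0$. Integrating this and using Corollary 7, we get
$$\eta(\tau)^2\le C\int_{\tau-2}^{\tau-1}I\le C\sup_{[\tau-2,\tau]}(x_0+x_+).\tag{6.2}$$

*Case 1: $x_0\le x_+$ for all large $\tau$.* Then $I\le CI_+$. Since $\kappa\mu_+=\lambda$, we get $x_+'\le-(2\lambda-C\eta)x_+$. So $x_+$ decays exponentially, and $\eta$ is integrable by (6.2). The same differential inequality now gives $x_+\le Ce^{-2\lambda\tau}$. By (6.2), $\eta\le Ce^{-\lambda\tau}$.

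*Case 2: $x_0>x_+$ at some large time.* Then $\Pi_0\ne0$. By (6.1), $(x_0-x_+)'\ge0$ wherever $x_0<x_+$. So $x_0\ge x_+$ at all later times.

The function $x=2x_0-x_+$ therefore lies in $[x_0,2x_0]$, and
$$x'\ge2\kappa I_+-C\eta(x_0+I_+)\ge-C\eta x .$$
Thus $x$ stays positive and $\sup_{[\tau-2,\tau]}x\le Cx(\tau)$. By (6.2), $\eta\le Cx^{1/2}$, so $x'\ge-Cx^{3/2}$ and $x\ge c\tau^{-2}$. Since $x\le CI\le C\eta^2$, we get $\eta\ge c/\tau$. ∎

## 7. Proofs of Theorems 1 and 3

**The subcritical range.** Here $H\subset L^{p+1}$ is compact, so the Rayleigh quotient has a minimizer. By (H2) it can be taken nonnegative. By (H4), a multiple of it is a positive steady state.

Along a sequence with $\nabla J(z(\tau_k))\to0$, compactness and (2.4) produce a profile $V$. If $u_0\ge0$, then $V=G(V^p)>0$.

If $V$ changes sign, then
$$\|V_\pm\|_{p+1}^2\le SE(V_\pm)\le S\|V_\pm\|_{p+1}^{p+1},$$
and hence $Q_\infty=\|V\|_{p+1}^{p-1}\ge2^\theta/S$. Since $Q$ is nonincreasing, the condition $Q(t)<2^\theta/S$ forces $V$ to have one sign. Propositions 10 and 11 now give parts (b), (c) and (d) of Theorem 1, also in the setting of Theorem 3(a).

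For part (a), fix any positive steady state $V$. Apply Proposition 9 with $\ell=\tau(t_0/2)$ and
$$\mathcal K=\{f\in H:\ E(f)\le Q(t_0/2)^{1/\theta},\ \|f\|_{p+1}^{p-1}\ge1/S\}.$$
Convexity of $\tau(t)$ gives $\tau(t_0)\ge2\ell$. We obtain (a) with $V$ in place of $g$, which completes Theorem 3(a).

It remains to compare $V$ with $g$. Let $B$ be a ball centred at a point $x_0\in\Omega$, with $\overline{3B}\subset\Omega$. Then $V\ge c>0$ on $B$. In Theorem 1 this is the weak Harnack inequality, and in Theorem 3(b) it follows from the lower bound on the kernel. So $V=G(V^p)\ge cG\mathbf 1_B$. Lemma 8(i) gives the reverse bound, and thus
$$V\asymp G\mathbf 1_B.\tag{7.1}$$
In Theorem 1, the interior Harnack inequality for $G(x,\cdot)$ gives $G\mathbf 1_B\asymp G(\cdot,x_0)\asymp g$ outside $2B$. On $2B$, both $G\mathbf 1_B$ and $g$ are bounded above and below by positive constants. In Theorem 3(b), integrating the kernel bounds over $B$ gives $G\mathbf 1_B\asymp d^\gamma$. This proves Theorem 1 and Theorem 3(b).

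**Proof of Theorem 3(c).** Fix a subcritical exponent $r\in(1,p]$ and a positive solution of $LV=V^r$. We have just shown that $V\asymp g$.

Let $M_0=\|u_0\|_\infty^m$. For $|s|>M_0$, replace $\beta(s)$ by $M_0^{p-r}|s|^{r-1}s$. The gradient flow of Section 2 exists for this nonlinearity. Its Euler steps preserve order. They also preserve the bound $v\le M_0$, because the Markov property gives $E(v,(v-M_0)_+)\ge0$.

So the flow satisfies $0\le v\le M_0$ and solves (1.1). It is the only bounded energy solution, since the $H^*$-distance between two such solutions is nonincreasing. The proofs of (2.1), of (2.3) and of the continuity of $v$ are unchanged. Extinction in finite time follows from
$$\frac d{dt}\int v^{p+1}\le-c\|v\|_{r+1}^2\le-c\Big(\int v^{p+1}\Big)^{\frac2{r+1}}.$$
The lower bound now follows from (4.1) and from Lemma 8(i) with exponent $r$.

For the upper bound, use (2.3) with $\sigma=1$ and $b_j=k(2-2^{-j})V$. Then $F_j\asymp\int\phi_j^2v^{p-1}$. Since $LV\ge0$, we have $F_{j+1}'+E(\phi_{j+1})\le0$. On $A_j=\{\phi_{j+1}>0\}$ we have $v\le C2^j\phi_j$.

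Put $\theta_r=\frac{r-1}{r+1}$. Since $(p-1)/\theta_r\ge p+1$ and $v\le M_0$,
$$F_{j+1}\le C\|\phi_{j+1}\|_{r+1}^2\Big(\int_{A_j}v^{(p-1)/\theta_r}\Big)^{\theta_r}\le CE(\phi_{j+1})(4^jF_j)^{\theta_r},$$
with $C$ independent of $k$. Also $F_0\le C|\{kV<M_0\}|\to0$ as $k\to\infty$, uniformly in time. Given $t_0>0$, Lemma 5 with $\ell=t_0/2$ yields a $k$ such that $v(t)\le2kV$ for all $t\ge t_0$. ∎

## 8. Hyperbolic space

Now $H=H^1(\mathbb H^n)$ and $E(f)=\int|\nabla f|^2$, with $n\ge3$ and $1<p<\frac{n+2}{n-2}$. We use three published results.

- **Uniqueness [MS].** The positive steady states are exactly the translates $V_x$, $x\in\mathbb H^n$, of one radially decreasing function. Write $J_0=J(V_x)$.
- **Nondegeneracy [GS].** The kernel of $-\Delta-pV_x^{p-1}$ in $H$ is the $n$-dimensional tangent space $\mathcal T_x$ of the $C^1$ family $x\mapsto V_x$.
- **Decomposition [BS, Theorem 3.3].** Let $z_k\ge0$ be bounded in $H$, with $\nabla J(z_k)\to0$. Then, along a subsequence, $z_k-\sum_{i=1}^NV_{x_k^i}\to0$ in $H$ for some $N\ge0$, where $d(x_k^i,x_k^j)\to\infty$ for $i\ne j$. Moreover $J(z_k)\to NJ_0$.

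We must rule out splitting into several bubbles and drift to infinity. As in Brendle's work on the Yamabe flow [Br], the point is that interaction between positive bubbles lowers the energy.

**Lemma 12.** For a sequence decomposed as above with $N\ge1$, and for large $k$,
$$J(z_k)\le NJ_0+C\|\nabla J(z_k)\|_H^2 .$$

*Proof.* Minimize $\|z_k-\sum_iV_{y^i}\|_H$ over $d(y^i,x_k^i)\le1$. The minimum tends to $0$. Moving $x_k^i$ to a fixed point $o$ by an isometry and taking weak limits shows that the minimizers satisfy $d(y^i,x_k^i)\to0$. So they are interior for large $k$.

Write $V_i=V_{y^i}$, $U=\sum_iV_i$ and $\zeta=z_k-U$. Then $\zeta\to0$ in $H$, and $\zeta$ is orthogonal in $H$ to each $\mathcal T_{y^i}$.

*Step 1.* We claim that $\|\zeta\|_H\le C\|\nabla J(z_k)-\nabla J(U)\|_H$. Suppose not. The derivative of $\nabla J$ is uniformly continuous on bounded sets. So, along a subsequence, $\hat\zeta=\zeta/\|\zeta\|_H$ satisfies
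$$\hat\zeta-pG(U^{p-1}\hat\zeta)\to0\quad\text{in }H .$$
Move $y^i$ to $o$. Then $U\to V_o$ pointwise. Any weak limit of $\hat\zeta$ lies in the kernel $\mathcal T_o$ and is orthogonal to it, so it is zero. The compactness of $H\subset\mathcal H$ gives $\int V_i^{p-1}\hat\zeta^2\to0$ for each $i$. Hence
$$1=p\int U^{p-1}\hat\zeta^2+o(1)\to0,$$
a contradiction. By the claim and Taylor's formula,
$$J(z_k)\le J(U)+C\|\nabla J(U)\|_H^2+C\|\nabla J(z_k)\|_H^2.\tag{8.1}$$
This proves the lemma if $N=1$.

*Step 2.* Let $N\ge2$. At each point, list the values of the $V_i$ as $a_1\ge\dots\ge a_N>0$. Put $\Lambda=\int a_1^pa_2$. Then $\Lambda\le\sum_{i\ne j}\int V_i^pV_j\to0$.

We have $0\le U^p-\sum_i a_i^p\le Ca_1^{p-1}a_2$ and $(a_1^{p-1}a_2)^{1+m}\le a_1^pa_2$. Since $\nabla J(U)=G(\sum_i V_i^p-U^p)$,
$$\|\nabla J(U)\|_H^2\le C\Lambda^{\frac{2p}{p+1}}=o(\Lambda).\tag{8.2}$$

Since $E(V_i,V_j)=\int V_i^pV_j=\int V_iV_j^p$, telescoping $U^{p+1}-\sum_ia_i^{p+1}$ gives
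$$NJ_0-J(U)=\int\sum_{j=2}^N\Big[\int_0^{a_j}\big((a_1+\dots+a_{j-1}+s)^p-s^p\big)ds-\frac12\sum_{i<j}\big(a_i^pa_j+a_ia_j^p\big)\Big].$$
Each bracket is nonnegative, because its first term is at least $\sum_{i<j}a_i^pa_j$ and $a_j\le a_i$ for $i<j$.

The bracket with $j=2$ equals $a_1^{p+1}h(a_2/a_1)$, where
$$h(t)=\int_0^t\big((1+s)^p-s^p\big)ds-\tfrac12(t+t^p).$$
This function is positive on $(0,1]$, and $h(t)/t\to\frac12$ as $t\to0$. So $h(t)\ge ct$ on $(0,1]$, and $J(U)\le NJ_0-c\Lambda$. Together with (8.1) and (8.2), this proves the lemma. ∎

**Proof of Theorem 2.** We claim that $\mathcal J\le C\|\nabla J(z)\|_H^2$ for all large $\tau$. Otherwise there are $\tau_k\to\infty$ with
$$\mathcal J(\tau_k)>k\|\nabla J(z(\tau_k))\|_H^2 .$$
The decomposition then applies to $z(\tau_k)$. By (2.4) we have $N\ge1$, and also $J_\infty=NJ_0$. This contradicts Lemma 12.

By (2.6) with $\vartheta=\frac12$, $Y$ converges exponentially fast in $L^2$. So $z$ converges in $L^{p+1}$ to a nonzero function $V\ge0$. Since $\nabla J(z)\to0$ along a sequence, $V$ is a steady state. Hence $V=V_{x_*}$ for some $x_*$.

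By Corollary 7, $\eta$ decays exponentially. Proposition 11 then gives $\eta\le Ce^{-\lambda\tau}$. Together with Proposition 9, this gives $z\asymp V$ for $\tau\ge\tau_0$. Finally, the proof of (7.1) applies, and $G\mathbf 1_B\asymp e^{-(n-1)d(\cdot,x_*)}$ for any ball $B\subset\mathbb H^n$. ∎

## 9. Proof of Corollary 4

We may assume $u_0\ne0$. By comparison, $T(u_0)\le T(\tilde u_0)$. Suppose that equality holds. Then $z\le\tilde z$, and the limits satisfy $V\le\tilde V$. Symmetry of $E$ gives $\int V\tilde V(\tilde V^{p-1}-V^{p-1})=0$, so $V=\tilde V$.

The function $\Phi(\tau)=\int(\tilde z^p-z^p)V$ is nonnegative and tends to $0$. Using $\tilde z^p-z^p\ge pz^{p-1}(\tilde z-z)$, we get
$$\Phi'=\Phi-\int(\tilde z-z)V^p\ge\Big(1-\tfrac1p\|V/z\|_\infty^{p-1}\Big)\Phi .$$
The coefficient is locally bounded on $(0,\infty)$ by Proposition 9, and it tends to $1-\frac1p>0$. If $\Phi$ were positive at some time, it would tend to infinity. So $\Phi\equiv0$, and $u(t)=\tilde u(t)$ for all $t>0$. Letting $t\to0$ gives $u_0=\tilde u_0$, a contradiction. ∎

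## References

[A] G. Akagi, *Rates of convergence to non-degenerate asymptotic profiles for fast diffusion via energy methods*, arXiv:2109.03960.

[AIM] G. Akagi, N. Ikoma, Y. Maekawa, *Optimal rate of convergence to nonradial asymptotic profiles for fast diffusion in thin annuli*, arXiv:2611.39380.

[AM] G. Akagi, Y. Maekawa, *Optimal rate of convergence to nondegenerate asymptotic profiles for fast diffusion in domains*, arXiv:2312.01685.

[AS] G. Akagi, F. Salin, *Energy solutions of the Cauchy–Dirichlet problem for fractional nonlinear diffusion equations*, arXiv:2403.20176.

[BC] P. Bénilan, M. G. Crandall, *Regularizing effects of homogeneous evolution equations*, in Contributions to Analysis and Geometry, Johns Hopkins Univ. Press, 1981.

[BF] M. Bonforte, A. Figalli, *Sharp extinction rates for fast diffusion equations on generic bounded domains*, Comm. Pure Appl. Math. 74 (2021).

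[BGKM] M. Bhakta, D. Ganguly, D. Karmakar, S. Mazumdar, *Sharp quantitative stability of Poincaré–Sobolev inequality in the hyperbolic space and applications to fast diffusion flows*, arXiv:2207.11024.

[BGV] M. Bonforte, G. Grillo, J. L. Vázquez, *Behaviour near extinction for the fast diffusion equation on bounded domains*, J. Math. Pures Appl. 97 (2012).

[BH] J. G. Berryman, C. J. Holland, *Stability of the separable solution for fast diffusion*, Arch. Rational Mech. Anal. 74 (1980).

[BII] M. Bonforte, P. Ibarrondo, M. Ispizua, *The Cauchy–Dirichlet problem for singular nonlocal diffusions on bounded domains*, arXiv:2203.12545.

[Br] S. Brendle, *Convergence of the Yamabe flow for arbitrary initial energy*, J. Differential Geom. 69 (2005).

[BS] M. Bhakta, K. Sandeep, *Poincaré–Sobolev equations in the hyperbolic space*, Calc. Var. Partial Differential Equations 44 (2012).

[Bz] H. Brézis, *Opérateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert*, North-Holland, 1973.

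[CM] M. Cranston, T. R. McConnell, *The lifetime of conditioned Brownian motion*, Z. Wahrsch. Verw. Gebiete 65 (1983).

[CMS] B. Choi, R. J. McCann, C. Seis, *Asymptotics near extinction for nonlinear fast diffusion on a bounded domain*, arXiv:2202.02769.

[DKV] E. DiBenedetto, Y. C. Kwong, V. Vespri, *Local space-analyticity of solutions of certain singular parabolic equations*, Indiana Univ. Math. J. 40 (1991).

[DS] E. B. Davies, B. Simon, *Ultracontractivity and the heat kernel for Schrödinger operators and Dirichlet Laplacians*, J. Funct. Anal. 59 (1984).

[FS] E. Feireisl, F. Simondon, *Convergence for semilinear degenerate parabolic equations in several space dimensions*, J. Dynam. Differential Equations 12 (2000).

[GM] G. Grillo, M. Muratori, *Radial fast diffusion on the hyperbolic space*, arXiv:1302.4093.

[GS] D. Ganguly, K. Sandeep, *Nondegeneracy of positive solutions of semilinear elliptic problems in the hyperbolic space*, Commun. Contemp. Math. 17 (2015).

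[JRX] T. Jin, X. Ros-Oton, J. Xiong, *Optimal regularity and fine asymptotics for the porous medium equation in bounded domains*, J. Reine Angew. Math. (2024).

[JX1] T. Jin, J. Xiong, *Regularity of solutions to the Dirichlet problem for fast diffusion equations*, arXiv:2201.10091.

[JX2] T. Jin, J. Xiong, *Bubbling and extinction for some fast diffusion equations in bounded domains*, arXiv:2008.01311.

[KY] T. König, M. Yu, *Sharp extinction rates for positive solutions of fast diffusion equations*, arXiv:2411.04783.

[MS] G. Mancini, K. Sandeep, *On a semilinear elliptic equation in $\mathbb H^n$*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008).

[MZ] F. Merle, H. Zaag, *Optimal estimates for blowup rate and behavior for nonlinear heat equations*, Comm. Pure Appl. Math. 51 (1998).

[Si] L. Simon, *Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

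[SV] G. Savaré, V. Vespri, *The asymptotic profile of solutions of a class of doubly nonlinear equations*, Nonlinear Anal. 22 (1994).
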